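\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{mdframed}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{restated}[1]{\par\medskip\noindent\textbf{#1.}\itshape}{\par\medskip}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\newcommand{\local}{\textsf{LOCAL}}
\newcommand{\congest}{\textsf{CONGEST}}
\newcommand{\Greedy}{\operatorname{Greedy}}
\newcommand{\Ball}{\operatorname{Ball}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Distributed Maximal Independent Set in Low Rank Hypergraphs\\ in Nearly Logarithmic Time}
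\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A maximal independent set (MIS) of a graph can be found in $O(\log n)$ distributed rounds by the 1986 algorithms of Luby and of Alon, Babai, and Itai. For hypergraphs, the best known bound in the \local{} model has been the $O(\log^2 n)$ of Kutten et al.\ [DISC 2014], even when every edge has only three vertices. We determine the randomized complexity of the problem up to $\poly(\log\log n)$ factors for hypergraphs of polynomial size and polylogarithmic rank.

Let the hypergraph have $n$ vertices, $m$ edges, and rank $r\ge2$, and let $N=n+m$. We prove the following.
\begin{itemize}
\item An MIS can be computed with high probability in $O(\log N\cdot\log r\cdot\log\log N)$ rounds in the \local{} model. This is $O(\log n\log\log n)$ for every constant rank, and $O(\log n\,(\log\log n)^2)$ when $m=\poly(n)$ and $r=\poly(\log n)$. Khoury and Schild [arXiv 2026] showed that $\Omega(\log n/\log\log n)$ rounds are needed already for graphs.
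\item For every fixed connected graph $F$, a maximal $F$-free vertex set can be computed in $O(\log n\log\log n)$ rounds. The previous bound was $O(\log^2 n)$.
\end{itemize}
Both results follow from a structural theorem on the random greedy algorithm: with high probability, deleting a vertex changes its output only within distance $O(\log N\cdot\log r\cdot\log\log N)$. No assumption on degrees or codegrees is needed.
\end{abstract}

\section{Introduction}

\paragraph{The Hypergraph MIS Problem} A hypergraph $H=(V,E)$ consists of $n$ vertices and $m$ non-empty subsets of $V$, called edges. Its \emph{rank} is the largest size of an edge. A set of vertices is \emph{independent} if it contains no edge, and \emph{dependent} otherwise. The complements of the maximal independent sets are the minimal hitting sets. Hypergraph MIS therefore covers the minimal set cover problem, as well as the search for maximal structures that avoid a list of forbidden local patterns.

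We work in the \local{} model. Two vertices are neighbors if they share an edge, and $\dist$ denotes the resulting distance. Every vertex starts out knowing the edges that contain it. In one synchronous round it can exchange messages of any size with its neighbors and compute without limit. If the network is instead the vertex--edge incidence graph, all round bounds change by a constant factor only.

\begin{mdframed}
\textsc{HypergraphMIS}: The input is a hypergraph $H=(V,E)$, together with an upper bound $N\ge n+m$ and an upper bound $r\in[2,N]$ on the rank, both known to all vertices. Each vertex outputs one bit. The vertices that output $1$ must form an independent set that is maximal under inclusion.
\end{mdframed}

For graphs, $O(\log n)$ rounds suffice \cite{Lub86,ABI86}. For hypergraphs, Kutten, Nanongkai, Pandurangan, and Robinson \cite{KNPR14} obtained $O(\log^2 n)$ rounds from the network decomposition of Linial and Saks \cite{LS93}. To our knowledge, no better bound in terms of $n$ was known even for rank three. The standard use of a network decomposition costs $\Omega((\log n/\log\log n)^2)$ rounds in the worst case, however fast the decomposition is computed (see \cite{GG24}). Balliu, Brandt, Kuhn, and Olivetti \cite{BBKO23} pointed out that no hypergraph algorithm comparable to Luby's in efficiency and simplicity was known. Our main result comes within a factor $O(\log\log n)$ of Luby's bound for every constant rank.

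\begin{theorem}\label{thm:main}
\textsc{HypergraphMIS} can be solved w.h.p.\footnote{That is, with probability at least $1-N^{-c}$, where $c>0$ is any constant fixed in advance. Hidden constants may depend on $c$. Since $N$ is only an upper bound, we assume that it exceeds a suitable constant.} in $O(\log N\cdot\log r\cdot\log\log N)$ rounds in the \local{} model.
\end{theorem}

Khoury and Schild \cite[Theorem 1.1]{KS26} proved that any randomized \local{} algorithm that finds an MIS of every $n$-vertex graph with constant probability needs $\Omega(\log n/\log\log n)$ rounds. Hence Theorem~\ref{thm:main} is optimal up to a factor $O((\log\log n)^2)$ for constant rank, where $\log N=O(\log n)$ holds automatically. It is optimal up to $O((\log\log n)^3)$ when $m=\poly(n)$ and $r=\poly(\log n)$. For $m=\poly(n)$ it improves on $O(\log^2 n)$ whenever $\log r=o(\log n/\log\log n)$. For larger ranks it gives no improvement.

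Ghaffari and Grunau \cite[Section 1.2]{GG24} list maximal vertex sets without a forbidden subgraph as a graph problem whose best randomized algorithm takes $O(\log^2 n)$ rounds. Theorem~\ref{thm:main} improves this bound as well.

\begin{corollary}\label{cor:apps}
In an $n$-node network, the following can be computed w.h.p.\ in the \local{} model.
\begin{enumerate}
\item For a fixed connected graph $F$ with at least one edge, a maximal set of vertices (or of edges) that spans no copy of $F$, in $O(\log n\log\log n)$ rounds.
\item A minimal set cover in $O(\log n\cdot\log f\cdot\log\log n)$ rounds, if the network is the set--element incidence graph and every element lies in between $1$ and $f$ sets, where $f\ge2$.
\end{enumerate}
\end{corollary}

\begin{table}[h]\centering\small
\caption{Bounds for hypergraph MIS in the \local{} model. Here $\Delta$ is the maximum degree, and $\tilde O$ hides $\log\log n$ factors.}\label{tbl:previous}
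\begin{tabular}{|l|l|l|l|}
\hline
Reference & Rounds & Rank & Type\\ \hline
Luby \cite{Lub86}, Alon et al.\ \cite{ABI86} & $O(\log n)$ & $2$ & Rand.\\ \hline
Kutten et al.\ \cite{KNPR14} & $O(\log^2 n)$ & any & Rand.\\ \hline
Balliu et al.\ \cite{BBKO23} & $O(\Delta^2\log r+\Delta\log r\log^* r+\log^* n)$ & any & Det.\\ \hline
Ghaffari and Grunau \cite{GG24} & $\tilde O(\log^2 n)$ & any & Det.\\ \hline
Khoury and Schild \cite{KS26} & $\Omega(\log n/\log\log n)$ & $2$ & Rand.\\ \hline
{\bf new} & $O(\log n\log\log n)$ & $O(1)$ & Rand.\\ \hline
{\bf new} & $O(\log N\cdot\log r\cdot\log\log N)$ & any & Rand.\\ \hline
\end{tabular}
\end{table}

Table~\ref{tbl:previous} lists the earlier bounds. A separate line of work concerns parallel algorithms and the \congest{} model, where messages are short. The algorithm of Beame and Luby \cite{BL90}, as analyzed by Kelsen \cite{Kel92} and improved by Harris \cite{Har19}, takes time $(\log n)^{O(2^r)}$ for fixed $r$. Kutten et al.\ \cite{KNPR14} adapted this approach to \congest, and Kuhn and Zheng \cite{KZ18} obtained polylogarithmic bounds for linear hypergraphs. Our algorithm uses large messages.

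\paragraph{The Random Greedy Algorithm} Fix a uniformly random order of $V$. For $U\subseteq V$, scan the vertices of $U$ in this order, and accept a vertex whenever the accepted set stays independent. Call the result $\Greedy(U)$. We write $S+v$ and $S-v$ for $S\cup\{v\}$ and $S\setminus\{v\}$. Theorem~\ref{thm:main} is a consequence of the following statement.

\begin{theorem}\label{thm:locality}
For every constant $c>0$ there is $T=O(\log N\cdot\log r\cdot\log\log N)$ such that the following holds for every hypergraph with $n+m\le N$ and rank at most $r$, and for every vertex $x$. With probability at least $1-N^{-c}$, the sets $\Greedy(V)$ and $\Greedy(V-x)$ agree on all vertices at distance more than $T$ from $x$.
\end{theorem}

For graphs, Blelloch, Fineman, and Shun \cite{BFS12} bounded the dependency depth of the random greedy algorithm by $O(\log^2 n)$, and Fischer and Noever \cite{FN18} improved this to $O(\log n)$. Censor-Hillel, Haramaty, and Karnin \cite{CHK16} showed that a single change in a graph alters the output at $O(1)$ vertices in expectation. Local simulation of the algorithm in bounded degree graphs goes back to Nguyen and Onak \cite{NO08}. For hypergraphs, the process has been analyzed under regularity together with small codegrees \cite{BB16} or large girth \cite{NV21}.

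\paragraph{Overview of the techniques} We run the greedy algorithm on $V$ and on $V-x$ together, with the vertices arriving in continuous time. Call a vertex \emph{tainted} if one of the runs blocks it but the vertices accepted by both runs do not. The runs can come to disagree only at tainted vertices. We give each tainted vertex a weight that is exponential in its distance from $x$, and we bound the growth of the expected total weight. Such weights are a standard way to bound the speed of propagation in particle systems (see, e.g., \cite{Lig85}).

The difficulty with hypergraphs is that accepting a vertex shrinks edges, and so can create many new conflicts at once. We control this with an exchange property: a vertex accepted by both runs can be moved to an earlier time without changing the outcome or lowering its probability density. For graphs, arguments that change the position of a vertex in the order appear in \cite{YYI09,CHK16}. Here the exchange property shows that most conflicts have existed for some time $s$. A vertex with many conflicts is unlikely to survive that long, so every surviving vertex has $O((\log N)/s)$ conflicts.

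This bound alone would lose a factor $\log N$ and would not beat $O(\log^2 n)$. We therefore show that the taint rarely passes through three consecutive vertices that all have far more than $(\log\log N)/s$ conflicts. A potential function that looks two steps ahead of every tainted vertex turns this fact into the required growth bound.

\paragraph{Organization} Section~\ref{sec:algorithm} gives the algorithm and reduces its correctness to Theorem~\ref{thm:locality}. Section~\ref{sec:coupling} sets up the two coupled runs and the exchange property. Section~\ref{sec:locality} proves Theorem~\ref{thm:locality}. One calculus lemma is proved in the appendix.

\section{Hypergraph MIS in the LOCAL Model}\label{sec:algorithm}

In this section we assume Theorem~\ref{thm:locality}. Let $\Ball(v,T)=\{u:\dist(u,v)\le T\}$. In Algorithm~\ref{alg:mis}, every vertex solves the problem on its own ball and keeps its own part of the answer.

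\begin{algorithm}
\caption{\textsc{HypergraphMIS} with failure probability at most $N^{-c}$}\label{alg:mis}
\begin{algorithmic}[1]\small
\State Let $T$ be given by Theorem~\ref{thm:locality} for the constant $c+2$.
\State Every vertex $v$ draws an independent exponential random variable $\tau_v$ of rate $1$.
\State Every vertex $v$ learns $\tau_u$ for all $u\in\Ball(v,T)$, and all edges contained in $\Ball(v,T)$.
\State Ordering vertices by increasing $\tau$, vertex $v$ outputs $1$ if and only if $v\in\Greedy(\Ball(v,T))$.
\end{algorithmic}
\end{algorithm}

Only the order of the values $\tau_v$ is used. They can therefore be replaced by random integers of $O(\log N)$ bits, which are distinct w.h.p.

\begin{restated}{Theorem~\ref{thm:main}}
\textsc{HypergraphMIS} can be solved w.h.p.\ in $O(\log N\cdot\log r\cdot\log\log N)$ rounds in the \local{} model.
\end{restated}

\begin{proof}
Algorithm~\ref{alg:mis} takes $T$ rounds. The set $\Greedy(V)$ is an MIS, so it suffices to show that the algorithm outputs this set.

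Fix $v$. List the vertices outside $\Ball(v,T)$ as $x_1,\dots,x_j$ in some fixed way, and let $U_0=V$ and $U_i=U_{i-1}-x_i$. Consider the hypergraph formed by $U_{i-1}$ and the edges contained in it. Its distances are no smaller than those of $H$, so $v$ is at distance more than $T$ from $x_i$. By Theorem~\ref{thm:locality}, $\Greedy(U_{i-1})$ and $\Greedy(U_i)$ disagree on $v$ with probability at most $N^{-c-2}$. Since $U_j=\Ball(v,T)$, a union bound over $i$ and $v$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
For the first item, let the edges of $H$ be the vertex sets (or the edge sets) of the copies of $F$. Then $r=O(1)$ and $N=\poly(n)$. Since $F$ is connected, one round in $H$ can be simulated by $O(1)$ rounds in the network. For the second item, let $H$ have a vertex for every set and, for every element, an edge consisting of the sets that contain it. The rank is at most $f$, and the complement of an MIS is a minimal cover.
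\end{proof}

\section{Coupling Two Greedy Runs}\label{sec:coupling}

From now on, fix $H$, $x$, and $c$ as in Theorem~\ref{thm:locality}, and set
\[
\ell=\lceil(c+5)\log_2N\rceil,\qquad L=(2c+22)\ln N,\qquad k=\lceil\log_2L\rceil,\qquad \delta=2N^3e^{-L/2}.
\]
These values satisfy
\begin{equation}\label{eq:negligible}
N^2\,2^\ell\,\delta\le1 .
\end{equation}

\paragraph{The coupled process} Vertex $v$ arrives at time $\tau_v$, where the $\tau_v$ are independent exponential variables of rate $1$. Let $A_t$ and $B_t$ be the sets accepted by time $t$ in the runs on $V$ and on $V-x$, and let $\omega_t=(A_t,B_t)$.

A \emph{state} is any pair $\omega=(A,B)$ of independent sets with $x\notin B$. Its \emph{core} is $C=A\cap B$, and the vertices of $A\triangle B$ are \emph{discrepant}. A vertex $v\notin A\cup B$ \emph{fits} $A$ if $A+v$ is independent. It \emph{fits} $B$ if $v\ne x$ and $B+v$ is independent. We call a vertex $v\notin A\cup B$
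\begin{itemize}
\item \emph{open} if $C+v$ is independent;
\item \emph{free} if it fits both $A$ and $B$, in which case it is also open;
\item \emph{tainted} if it is open but not free.
\end{itemize}
Being open, being free, and fitting a run are all preserved when vertices are removed from $A$ or $B$. In particular, a vertex that is open or free at time $t$ was so at all earlier times. For a free vertex $a$ we write $\omega+a=(A+a,B+a)$. For $a\in C$ we write $\omega-a=(A-a,B-a)$.

A vertex outside $A_t\cup B_t$ that has already arrived fits neither run. Since exponential variables are memoryless, $\omega_t$ is a continuous time Markov chain: at rate $1$, each vertex that fits at least one run joins every run that it fits. Let $Q(\omega)$ be the number of such vertices, which is the total transition rate out of $\omega$.

For an open vertex $v$, define its set of \emph{conflicts} and its \emph{degree} by
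\[
\Gamma(v)=\{y\ne v:\ y\text{ is free and }C+v+y\text{ is dependent}\},\qquad D(v)=|\Gamma(v)| .
\]
When a vertex of $\Gamma(v)$ arrives, $v$ stops being open. For $y\in\Gamma(v)$, both $C+v$ and $C+y$ are independent, so some edge $e$ satisfies $\{v,y\}\subseteq e\subseteq C+v+y$. For each state and each such pair $(v,y)$ we fix one such edge and call it the \emph{witness} of the pair. We write $\Gamma_u$ and $D_u$ when the state in question is $\omega_u$.

\paragraph{The exchange property} A \emph{history} on $[0,t]$ consists of a final state $(A,B)$ and a time $\tau_a\in[0,t]$ for each $a\in A\cup B$. It is \emph{feasible} if each of these vertices, at its time, fits exactly those runs whose final set contains it. All transitions have rate $1$. Hence, with respect to Lebesgue measure on the times, a feasible history has probability density
\[
\exp\Big(-\int_0^tQ(\omega_u)\,du\Big),
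\]
and an infeasible one has density $0$. We ignore ties, which have measure zero.

\begin{lemma}[Exchange]\label{lem:exchange}
Consider a feasible history on $[0,t]$ with states $\omega_u$.
\begin{enumerate}
\item[(a)] Let $a$ be in the core of $\omega_t$. Moving $a$ from time $\tau_a$ to an earlier time $\tau$ gives a feasible history with the same final state. The density is multiplied by at least $e^{\tau_a-\tau}$.
\item[(b)] Let $a$ be free in $\omega_t$. Inserting $a$ into both runs at a time $\tau\in[0,t]$ gives a feasible history with final state $\omega_t+a$. The density is multiplied by at least $\exp\big(\int_\tau^t(1+D_u(a))\,du\big)$, where $D_u$ refers to the original history.
\end{enumerate}
Neither operation changes the set of discrepant vertices at any time.
\end{lemma}

\begin{proof}
Let $J=[\tau,\tau_a)$ in case (a) and $J=[\tau,t]$ in case (b). For $u\in J$, the vertex $a$ is free in $\omega_u$ and the operation replaces $\omega_u$ by $\omega_u+a$. All other states are unchanged. This proves the last claim.

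A vertex that is supposed to join a run fits that run, because the final set of the run is independent. A vertex that did not fit a run at its time still does not fit it, because the run has only grown. So the new history is feasible.

Finally, let $a$ be free in $\omega$. Every vertex counted by $Q(\omega+a)$ is counted by $Q(\omega)$. The vertex $a$ and the vertices of $\Gamma(a)$ are counted by $Q(\omega)$ but not by $Q(\omega+a)$. Thus $Q(\omega)-Q(\omega+a)\ge1+D(a)$, and integrating over $J$ gives both density bounds.
\end{proof}

Call an event $\cG$ \emph{admissible at time $t$} if it is determined by the set $A_{t'}\triangle B_{t'}$ for some $t'\le t$. The sure event is admissible. Both operations of Lemma~\ref{lem:exchange} preserve admissible events. Let $\theta(t)=e^t-1$. Integrating Lemma~\ref{lem:exchange}(b) over $\tau$ and over all histories, we obtain, for every state $\omega$ and every vertex $a$ that is free in $\omega$,
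\begin{equation}\label{eq:exchange}
\Pr[\cG,\ \omega_t=\omega+a]\ \ge\ \theta(t)\cdot\Pr[\cG,\ \omega_t=\omega].
\end{equation}

\paragraph{The time scale} Early in the process, a large edge is unlikely to be almost complete. To use this, let $p(t)=1-e^{-t}$ be the probability that a given vertex has arrived by time $t>0$, and define
\[
\kappa(t)=\min\Big\{r,\ 2+\frac{L}{\ln(1/p(t))}\Big\},\qquad
\rho(t)=1+\frac{\kappa(t)}{\theta(t)},\qquad
s(t)=\frac1{16\rho(t)} .
\]
Here $\kappa$ plays the role of the rank at time $t$, and $s$ is the time scale on which new conflicts form. We omit the argument when it is $t$. The following lemma is proved in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:calculus}
The function $s$ is non-decreasing and $\frac1{16}$-Lipschitz, and $s(t)\le t/16$. Moreover,
\[
\int_{e^{-L}}^{L}\rho(t)\,dt=O(L\log r).
\]
\end{lemma}

A state $(A,B)$ is \emph{regular} at time $t$ if every edge with at most two vertices outside $A\cup B$ has size at most $\kappa$. In a regular state, all witnesses have size at most $\kappa$.

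A witness in $\omega_t$ is \emph{old} if all of its core vertices arrived by time $t-s$. If the witness of $(v,y)$ is old, then
\begin{equation}\label{eq:old}
y\in\Gamma_u(v)\qquad\text{for all }u\in[t-s,t],
\end{equation}
because $v$ was open and $y$ was free at all times up to $t$.

\begin{lemma}[Most conflicts are old]\label{lem:old}
Condition on an admissible event and on $\omega_t=\omega$, where $\omega$ is regular. Then each witness is old with probability at least $7/8$. For each open vertex $v$, with probability at least $3/4$ we have $D_u(v)\ge D_t(v)/2$ for all $u\in[t-s,t]$.
\end{lemma}

\begin{proof}
Let $a$ be a core vertex, and condition also on the times of all other vertices of $A_t\cup B_t$. By Lemma~\ref{lem:exchange}(a), the conditional density of $\tau_a$ on $[0,t]$ is $e^{-\tau}$ times a non-increasing function of $\tau$. Therefore
\[
\Pr[\tau_a>t-s]\le\frac{\int_{t-s}^te^{-\tau}d\tau}{\int_0^te^{-\tau}d\tau}=\frac{e^s-1}{\theta}\le\frac{2s}{\theta}\le\frac1{8\kappa}.
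\]
A union bound over the at most $\kappa$ core vertices of a witness proves the first claim. By Markov's inequality, with probability at least $3/4$ at least half of the pairs $(v,y)$ with $y\in\Gamma_t(v)$ have old witnesses. The second claim now follows from \eqref{eq:old}.
\end{proof}

The next lemma is the analogue of the degree bound for the greedy algorithm on graphs in \cite{BFS12}.

\begin{lemma}\label{lem:degree}
For every $t>0$, with probability at least $1-\delta$, the state $\omega_t$ is regular and every open vertex has degree at most $L/s$.
\end{lemma}

\begin{proof}
An edge $e$ with $|e|>\kappa$ has $|e|-2>L/\ln(1/p)$, since $|e|\le r$. The probability that at least $|e|-2$ of its vertices have arrived is at most $n^2p^{|e|-2}\le n^2e^{-L}$. So $\omega_t$ is irregular with probability at most $N^3e^{-L}$.

Fix $v$, and let $S$ be the set of states in which $v$ is open and $D(v)\ge L/(2s)$. From any state of $S$, the chain leaves $S$ at rate at least $L/(2s)$. Hence it stays in $S$ throughout $[t-s,t]$ with probability at most $e^{-L/2}$. On the other hand, suppose that $\omega_t$ is regular, $v$ is open in it, and $D_t(v)>L/s$. By Lemma~\ref{lem:old}, the chain has then stayed in $S$ throughout $[t-s,t]$ with conditional probability at least $3/4$. So this situation has probability at most $\frac43e^{-L/2}$. A union bound over $v$ finishes the proof.
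\end{proof}

\section{Locality of the Random Greedy Algorithm}\label{sec:locality}

We will cut time into $O(k\log r)$ intervals and show that the discrepant vertices advance by at most $\ell$ in each. The work lies in a growth bound for a potential function.

\paragraph{The potential} Fix an integer $d\ge0$, a time $t'>0$, and an event $\cG$ determined by $A_{t'}\triangle B_{t'}$. For $t\ge t'$ and a function $X$ of the state, write $\avg{X}=\E[X(\omega_t)\mathbf 1_{\cG}]$. Give each vertex the weight
\[
\mu(v)=2^{\min\{\ell,\ \max\{0,\ \dist(x,v)-d\}\}} .
\]
Then $1\le\mu\le2^\ell$, and $\mu(v)\le2\mu(w)$ whenever $v$ and $w$ share an edge. For an open vertex $v$, let
\[
g_1(v)=\Big(\frac{s\,D(v)}{8k}\Big)^k,\qquad g_2(v)=s\sum_{z\in\Gamma(v)}g_1(z),\qquad f_i(v)=\min\{1,g_i(v)\}\quad(i=1,2).
\]
Roughly, $f_1(v)$ indicates that $v$ has degree at least $8k/s$, and $f_2(v)$ indicates that $v$ has many conflicts of such degree. Put $f(v)=1+f_1(v)+2f_2(v)$ if $v$ is tainted and $f(v)=0$ otherwise, so that $0\le f\le4$. We write $f(v;\omega)$ to make the state explicit. Finally, let
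\[
M=\sum_{w\text{ tainted}}\mu(w),\qquad \Phi=\sum_{v\in V}\mu(v)f(v),\qquad \Psi(t)=\avg{\Phi} .
\]
Note that $M\le\Phi\le4M$.

The next three lemmas bound three sources of growth. In each of them, irregular states contribute little, by Lemma~\ref{lem:degree} and \eqref{eq:negligible}. We begin with arrivals that join both runs. Let $\alpha^+=\max\{\alpha,0\}$.

\begin{lemma}\label{lem:common}
$\displaystyle\avg{\sum_{a\text{ free}}\ \sum_{v\in V}\mu(v)\big(f(v;\omega+a)-f(v;\omega)\big)^+}=O(k\rho)\,(\avg M+1)$.
\end{lemma}

\begin{proof}
Apply \eqref{eq:exchange} and rename $\omega+a$ as $\omega$. The left side is at most
\[
\frac1\theta\avg{\sum_{v\text{ tainted}}\mu(v)\sum_{a\in C}\big(f(v;\omega)-f(v;\omega-a)\big)^+}.
\]
Irregular states contribute at most $4N^22^\ell\delta/\theta=O(\rho)$. Since $\kappa/\theta\le\rho$, it remains to show that the inner sum is $O(k\kappa)$ when $\omega$ is regular and $v$ is tainted.

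The vertex $v$ is open in every state $\omega-a$. If $v=x$, it is never free. Otherwise, fix an edge contained in $A+v$ or in $B+v$. This edge has size at most $\kappa$, and $v$ is still tainted in $\omega-a$ unless $a$ belongs to it. So the vertices $a$ for which $v$ is not tainted in $\omega-a$ contribute at most $4\kappa$.

It remains to bound the changes of $f_1$ and $f_2$. Up to factors that do not depend on the state, $g_1(v)$ counts the tuples in $\Gamma(v)^k$, and $g_2(v)$ counts the tuples $(z,y_1,\dots,y_k)$ with $z\in\Gamma(v)$ and all $y_j\in\Gamma(z)$. Free vertices stay free in $\omega-a$. Hence a tuple counted in $\omega$ is also counted in $\omega-a$, unless $a$ lies in one of its at most $k+1$ witnesses. Writing $\alpha=g_i(v;\omega)$ and $\alpha_a=g_i(v;\omega-a)$, we get $\sum_{a\in C}(\alpha-\alpha_a)^+\le(k+1)\kappa\,\alpha$. If $\alpha=0$, then $f_i(v)$ cannot decrease. If $\alpha>0$, then
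\[
\sum_{a\in C}\big(\min\{1,\alpha\}-\min\{1,\alpha_a\}\big)^+\le\sum_{a\in C}\frac{(\alpha-\alpha_a)^+}{\alpha}\le(k+1)\kappa .
\]
The inner sum is therefore at most $4\kappa+3(k+1)\kappa$.
\end{proof}

A tainted vertex $w$ fits at most one run. When it joins that run, it taints all of $\Gamma(w)$. It may taint further vertices through edges that contain other discrepant vertices. If $w$ fits $R\in\{A,B\}$, let
\[
W(w)=\{v\notin\Gamma(w):\ v\text{ is free and }R+w+v\text{ is dependent}\}.
\]
If $w$ fits neither run, let $W(w)=\emptyset$.

\begin{lemma}\label{lem:indirect}
$\displaystyle\avg{\sum_{w\text{ tainted}}\mu(w)\,|W(w)|}=O(\rho)\,(\avg M+1)$.
\end{lemma}

\begin{proof}
Let $v\in W(w)$ in the state $\omega$, and let $w$ fit $R$. Since $v\notin\Gamma(w)$, the vertex $w$ is still open in $\omega+v$, and hence tainted. The set $(R+v)+w$ contains an edge, and every such edge contains $v$, because $R+w$ is independent.

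Conversely, consider a regular state $\omega'$ and a vertex $w$ that is tainted in it. For each of the two runs $R'$ of $\omega'$, fix an edge inside $R'+w$ if there is one. By the above, every $v$ such that $v\in W(w)$ holds in $\omega'-v$ lies in one of these edges. So there are at most $2\kappa$ such vertices. Now \eqref{eq:exchange} bounds the left side by $(2\kappa\avg M+N^22^\ell\delta)/\theta$.
\end{proof}

The third lemma is the one that saves a logarithmic factor. By Lemma~\ref{lem:exchange}(b), inserting a vertex multiplies the density by a factor exponential in its degree. This pays for the factor $L$ in Lemma~\ref{lem:degree}.

\begin{lemma}\label{lem:ahead}
For a tainted vertex $w$ and $v\in\Gamma(w)$, let $h(w,v)=\min\big\{1,\ s\sum_{z\in\Gamma(v)\setminus\Gamma(w)}g_1(z)\big\}$. Then
\[
\avg{\sum_{w\text{ tainted}}\mu(w)\sum_{v\in\Gamma(w)}h(w,v)}=O(\rho)\,(\avg M+1).
\]
\end{lemma}

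\begin{proof}
Irregular states contribute at most $N^22^\ell\delta\le1$. For vertices $w,v,z$, let $I_{wvz}$ be the indicator that the state is regular, $w$ is tainted, $v\in\Gamma(w)$, and $z\in\Gamma(v)\setminus\Gamma(w)$. The inequality $\alpha^k\le k^ke^\alpha$ with $\alpha=sD(z)/4$ gives $g_1(z)\le2^{-k}e^{sD(z)/4}\le e^{sD(z)/4}/L$. So regular states contribute at most
\begin{equation}\label{eq:triples}
\frac sL\sum_{w,v,z}\mu(w)\avg{I_{wvz}\,e^{sD(z)/4}} .
\end{equation}

Fix $w,v,z$. Call a feasible history on $[0,t]$ \emph{good} if it satisfies $\cG$, its final state has $I_{wvz}=1$, the witnesses of $(w,v)$ and $(v,z)$ are old, and $D_u(z)\ge D_t(z)/2$ for all $u\in[t-s,t]$. Given $\cG$ and any final state with $I_{wvz}=1$, Lemma~\ref{lem:old} shows that the history is good with probability at least $1-\frac18-\frac18-\frac14=\frac12$.

Take a good history and insert $z$ at a time $\tau\in(t-s,\,t-s/2)$. By Lemma~\ref{lem:exchange}(b), the density is multiplied by at least $e^{sD_t(z)/4}$. The new history has the following properties.
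\begin{enumerate}
\item[(i)] It satisfies $\cG$, and $w$ is tainted at time $t$. Indeed, $w$ is still open because $z\notin\Gamma_t(w)$ in the original history, and it is still not free.
\item[(ii)] We have $v\in\Gamma_{t-s}(w)$. This follows from \eqref{eq:old}, since nothing has changed up to time $t-s$.
\item[(iii)] The vertex $v$ is open just before the arrival of $z$, and not open after it. Indeed, $v$ was free throughout the original history, and the core vertices of the witness of $(v,z)$ arrived before $\tau$.
\end{enumerate}
Let $\mathcal E_{wvz}$ be the event that (i)--(iii) hold. The insertion map, from pairs consisting of a history and a time $\tau$ to histories, is injective and preserves Lebesgue measure. Hence
\[
\Pr[\mathcal E_{wvz}]\ \ge\ \frac12\cdot\frac s2\cdot\avg{I_{wvz}\,e^{sD(z)/4}} .
\]

A vertex stops being open at most once. So by (iii), for fixed $w$ and $v$ the events $\mathcal E_{wvz}$ are disjoint for different $z$. By (i) and (ii), the expression \eqref{eq:triples} is therefore at most
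\[
\frac4L\ \E\Big[\mathbf 1_{\cG}\sum_{w\text{ tainted in }\omega_t}\mu(w)\,D_{t-s}(w)\Big].
\]
Lemma~\ref{lem:calculus} gives $t-s>0$ and $s(t-s)\ge s/2$. By Lemma~\ref{lem:degree} at time $t-s$, with probability at least $1-\delta$ all degrees $D_{t-s}(w)$ are at most $2L/s$. The last display is thus at most
\[
\frac4L\Big(\frac{2L}s\avg M+N^22^\ell\delta\Big)\le128\rho\avg M+4 .\qedhere
\]
\end{proof}

\paragraph{Growth of the potential} One term remains. A tainted vertex $w$ arrives at rate $1$ and may then taint the $D(w)$ vertices of $\Gamma(w)$. We balance this against the fact that $w$ stops being open at rate at least $D(w)$.

\begin{lemma}\label{lem:growth}
There is an absolute constant $c_0\ge1$ such that $\Psi'(t)\le c_0\,k\,\rho(t)\,(\Psi(t)+1)$ for almost every $t\ge t'$.
\end{lemma}

\begin{proof}
The event $\cG$ is determined at time $t'$, the state space is finite, and $s$ is Lipschitz. So $\Psi$ is locally Lipschitz, and the forward equation of the chain gives, for almost every $t\ge t'$,
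\[
\Psi'(t)=\avg{\frac{\partial\Phi}{\partial t}+\sum_{\omega\to\omega'}\big(\Phi(\omega')-\Phi(\omega)\big)},
\]
where the sum runs over the transitions out of the current state $\omega$.

\emph{Dependence on $t$.} In a fixed state, $g_1$ and $g_2$ are proportional to $s^k$ and $s^{k+1}$. By Lemma~\ref{lem:calculus}, $s'/s\le\rho$. Hence $\partial f_i/\partial t\le(k+1)\rho$, and $\partial\Phi/\partial t\le3(k+1)\rho M$.

\emph{A free vertex $a$ joins both runs.} The increases of the terms $\mu(v)f(v)$ are bounded by Lemma~\ref{lem:common}. Among the decreases we keep only one kind: if $w$ is tainted and $a\in\Gamma(w)$, then $f(w)$ drops to $0$. Summed over $a$, these decreases give
\begin{equation}\label{eq:loss}
-\sum_{w\text{ tainted}}\mu(w)\,D(w)\,\big(1+f_1(w)+2f_2(w)\big).
\end{equation}

\emph{A tainted vertex $w$ joins one run.} The core does not change, no vertex becomes free, and the vertices of $\Gamma(w)$ stop being free. So for every vertex $v$ that remains open, the new conflict set is contained in $\Gamma(v)\setminus\Gamma(w)$. In particular, $f$ does not increase at vertices that were already tainted. The newly tainted vertices are those of $\Gamma(w)\cup W(w)$. Each of them shares an edge with $w$, and so has weight at most $2\mu(w)$. For $v\in W(w)$, the new value of $f(v)$ is at most $4$. For $v\in\Gamma(w)$, it is at most $1+f_1(v)+2h(w,v)$, evaluated in the old state. The total increase from these transitions is therefore at most
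\begin{equation}\label{eq:gain}
\sum_{w\text{ tainted}}\mu(w)\Big(8|W(w)|+4\sum_{v\in\Gamma(w)}h(w,v)+2\sum_{v\in\Gamma(w)}\big(1+f_1(v)\big)\Big).
\end{equation}

Lemmas~\ref{lem:indirect} and~\ref{lem:ahead} bound the first two terms of \eqref{eq:gain}. Add the third term to \eqref{eq:loss}. The coefficient of $\mu(w)$ in the sum is
\[
D(w)\big(1-f_1(w)\big)+2\Big(\sum_{v\in\Gamma(w)}f_1(v)-D(w)f_2(w)\Big).
\]
The first summand vanishes if $D(w)\ge8k/s$, so it is always at most $8k/s$. If $f_2(w)=1$, the second summand is at most $0$. If $f_2(w)<1$, then $\sum_{v\in\Gamma(w)}f_1(v)\le g_2(w)/s<1/s$. The coefficient is thus at most $(8k+2)/s=O(k\rho)$.

Altogether, $\Psi'(t)\le O(k\rho)(\avg M+1)$, and $\avg M\le\Psi(t)$.
\end{proof}

\begin{restated}{Theorem~\ref{thm:locality}}
For every constant $c>0$ there is $T=O(\log N\cdot\log r\cdot\log\log N)$ such that the following holds for every hypergraph with $n+m\le N$ and rank at most $r$, and for every vertex $x$. With probability at least $1-N^{-c}$, the sets $\Greedy(V)$ and $\Greedy(V-x)$ agree on all vertices at distance more than $T$ from $x$.
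\end{restated}

\begin{proof}
By Lemma~\ref{lem:calculus}, we can choose times $e^{-L}=t_0<t_1<\dots<t_q=L$ with $q=O(k\log r)$ such that
\[
\int_{t_j}^{t_{j+1}}c_0\,k\,\rho(t)\,dt\le\ln N\qquad\text{for all }0\le j<q.
\]
Let $\cG_j$ be the event that every discrepant vertex at time $t_j$ is at distance less than $j\ell$ from $x$. With probability at least $1-2Ne^{-L}$, all vertices arrive during $(t_0,t_q)$. In that case $\cG_0$ holds and $\omega_{t_q}=(\Greedy(V),\Greedy(V-x))$.

We bound the probability that $\cG_j$ holds and $\cG_{j+1}$ fails. Use the potential with $t'=t_j$, $\cG=\cG_j$, and $d=j\ell$. A tainted vertex $v\ne x$ lies in an edge that is contained in $A+v$ or $B+v$ but not in $C+v$. This edge contains a discrepant vertex. So on $\cG_j$, every tainted vertex at time $t_j$ is within distance $d$ of $x$ and has weight $1$. It follows that $\Psi(t_j)\le4n$. Integrating Lemma~\ref{lem:growth} gives
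\[
\avg M\le\Psi(t)\le N(4n+1)\le5N^2\qquad\text{for all }t\in[t_j,t_{j+1}].
\]

If $\cG_j$ holds and $\cG_{j+1}$ fails, then some vertex at distance at least $(j+1)\ell$ from $x$ becomes discrepant during $(t_j,t_{j+1}]$. This vertex has weight $2^\ell$, and it is tainted just before it arrives. In any state, such transitions have total rate at most $2^{-\ell}M$. Bounding the probability by the expected number of these transitions, we get
\[
\Pr[\cG_j\setminus\cG_{j+1}]\le\int_{t_j}^{t_{j+1}}2^{-\ell}\avg M\,dt\le5N^{-c-3}\,(t_{j+1}-t_j).
\]
Now sum over $j$. Except with probability $2Ne^{-L}+5LN^{-c-3}\le N^{-c}$, the two outputs differ only within distance $T=q\ell=O(\log N\cdot\log r\cdot\log\log N)$ of $x$.
\end{proof}

Two \emph{open questions} remain. The first is whether the factor $\log\log N$ can be removed from Theorem~\ref{thm:locality}, as it can for graphs \cite{FN18}. The second is whether some other algorithm solves \textsc{HypergraphMIS} in $\log N\cdot\poly(\log\log N)$ rounds for every rank.

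\begin{thebibliography}{KNPR14}\small

\bibitem[ABI86]{ABI86} N. Alon, L. Babai, and A. Itai. A fast and simple randomized parallel algorithm for the maximal independent set problem. \emph{J. Algorithms}, 7(4):567--583, 1986.

\bibitem[BB16]{BB16} P. Bennett and T. Bohman. A note on the random greedy independent set algorithm. \emph{Random Structures \& Algorithms}, 2016. arXiv:1308.3732.

\bibitem[BBKO23]{BBKO23} A. Balliu, S. Brandt, F. Kuhn, and D. Olivetti. Distributed maximal matching and maximal independent set on hypergraphs. In \emph{SODA}, 2023. arXiv:2211.01945.

\bibitem[BFS12]{BFS12} G. E. Blelloch, J. T. Fineman, and J. Shun. Greedy sequential maximal independent set and matching are parallel on average. In \emph{SPAA}, 2012.

\bibitem[BL90]{BL90} P. Beame and M. Luby. Parallel search for maximal independence given minimal dependence. In \emph{SODA}, 1990.

\bibitem[CHK16]{CHK16} K. Censor-Hillel, E. Haramaty, and Z. Karnin. Optimal dynamic distributed MIS. In \emph{PODC}, 2016.

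\bibitem[FN18]{FN18} M. Fischer and A. Noever. Tight analysis of parallel randomized greedy MIS. In \emph{SODA}, 2018. arXiv:1707.05124.

\bibitem[GG24]{GG24} M. Ghaffari and C. Grunau. Near-optimal deterministic network decomposition and ruling set, and improved MIS. In \emph{FOCS}, 2024. arXiv:2410.19516.

\bibitem[Har19]{Har19} D. G. Harris. Derandomized concentration bounds for polynomials, and hypergraph maximal independent set. \emph{ACM Trans. Algorithms}, 2019. arXiv:1609.06156.

\bibitem[Kel92]{Kel92} P. Kelsen. On the parallel complexity of computing a maximal independent set in a hypergraph. In \emph{STOC}, 1992.

\bibitem[KNPR14]{KNPR14} S. Kutten, D. Nanongkai, G. Pandurangan, and P. Robinson. Distributed symmetry breaking in hypergraphs. In \emph{DISC}, 2014. arXiv:1405.1649.

\bibitem[KS26]{KS26} S. Khoury and A. Schild. No truly sublogarithmic-round algorithm for distributed MIS in the LOCAL model. arXiv:2610.18215, 2026.

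\bibitem[KZ18]{KZ18} F. Kuhn and C. Zheng. Efficient distributed computation of MIS and generalized MIS in linear hypergraphs. arXiv:1805.03357, 2018.

\bibitem[Lig85]{Lig85} T. M. Liggett. \emph{Interacting Particle Systems}. Springer, 1985.

\bibitem[LS93]{LS93} N. Linial and M. Saks. Low diameter graph decompositions. \emph{Combinatorica}, 13(4):441--454, 1993.

\bibitem[Lub86]{Lub86} M. Luby. A simple parallel algorithm for the maximal independent set problem. \emph{SIAM J. Comput.}, 15(4):1036--1053, 1986.

\bibitem[NO08]{NO08} H. N. Nguyen and K. Onak. Constant-time approximation algorithms via local improvements. In \emph{FOCS}, 2008.

\bibitem[NV21]{NV21} J. Nie and J. Verstra\"ete. Randomized greedy algorithm for independent sets in regular uniform hypergraphs with large girth. \emph{Random Structures \& Algorithms}, 2021. arXiv:2005.00064.

\bibitem[YYI09]{YYI09} Y. Yoshida, M. Yamamoto, and H. Ito. An improved constant-time approximation algorithm for maximum matchings. In \emph{STOC}, 2009.

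\end{thebibliography}

\appendix
\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:calculus}]
Since $1/p=1+1/\theta$, we have
\[
\frac\kappa\theta=\min\Big\{\frac r\theta,\ \frac2\theta+\frac{L}{\theta\ln(1+1/\theta)}\Big\}.
\]
Both $\theta$ and $\theta\ln(1+1/\theta)$ increase with $t$. So $\rho$ is non-increasing and $s$ is non-decreasing. The function $\kappa$ is continuous, piecewise smooth, non-decreasing, and at least $2$. Using $\theta'=1+\theta$, we get
\[
-\rho'\le\frac{\kappa\,\theta'}{\theta^2}=\frac\kappa\theta\Big(1+\frac1\theta\Big)\le\rho^2
\]
wherever the derivative exists. Hence $s'=-\rho'/(16\rho^2)\le1/16$. As $s(t)\to0$ for $t\to0$, this also gives $s(t)\le t/16$.

For the integral, the constant term of $\rho$ contributes at most $L$. It remains to integrate $\kappa/\theta$.

For $t\le1$, write $t=e^{-u}$. We have $\theta\ge t$ and $p\le\min\{t,1-1/e\}$, so $\ln(1/p)\ge\max\{u,1/3\}\ge(1+u)/4$. Splitting the range at $u=L/r$ gives
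\[
\int_{e^{-L}}^1\frac\kappa\theta\,dt\le\int_0^L\min\Big\{r,\ 2+\frac{4L}{1+u}\Big\}\,du\le L+2L+4L\ln\frac{1+L}{1+L/r}\le3L+4L\ln r .
\]

For $t\ge1$, we have $\theta\ge e^t/2\ge1$ and $\theta\ln(1+1/\theta)\ge\ln2$. So $\kappa/\theta\le\min\{2re^{-t},\,2+2L\}$. Splitting the range at $t=1+\ln r$ gives
\[
\int_1^{L}\frac\kappa\theta\,dt\le(2+2L)\ln r+1 .
\]
Since $r\ge2$, the total is $O(L\log r)$.
\end{proof}

\end{document}
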